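\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Td}{\mathbb{T}^d}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{algorithm}{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{Minimax Estimation and Efficient Inference\\ for Optimal Transport Plans}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Many applications of optimal transport depend on where mass is sent, and hence on integrals of a test function against the optimal plan. Root-$n$ inference for such integrals is available for regularized plans, and in low dimension when one marginal is known. The unregularized two-sample problem has remained open, as has the best possible rate. We resolve it for smooth test functions and $s$-smooth densities on the $d$-dimensional torus. First, we show that the bias of a first-order estimator is essentially a density error times a transport map error. Second, we remove this bias using undersmoothed density estimates from separate samples. The resulting estimator is root-$n$ consistent and efficient when $s>\max\{d/4-1,(\sqrt{d-1}-1)/2\}$, and yields a central limit theorem for the whole plan. Third, we prove that this threshold is sharp, and that for generic test functions the minimax exponent is
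$\min\{\frac12,\frac{2(1+2s)}{4s+d},\frac{(1+s)(1+2s)}{2s+d}\}$.
Under more smoothness we also obtain efficient inference for the optimal transport colocalization curve, in every dimension.
\end{abstract}

\noindent{\it Keywords: influence function, minimax rate, Monge--Amp\`ere equation, sample splitting.}

\section{Introduction}

Optimal transport is widely used to couple two populations that are only observed separately, such as cells before and after a stimulus, or two kinds of protein in an image. Scientific questions then concern the optimal plan $\Pi$. Examples are the correlation between features of coupled units and the distribution of the distance traveled. These are parameters of the form $\psi=\int\eta\,d\Pi$.

The transport \emph{map} is by now well understood. For $s$-smooth densities in dimension $d\ge3$ it can be estimated in $L_2$ at the rate $n^{-(1+s)/(2s+d)}$ (H\"utter and Rigollet, 2021; Deb et al., 2021; Manole et al., 2024), and pointwise limit laws are known (Manole et al., 2023; Gonz\'alez-Sanz and Sheng, 2024). This rate is slower than root-$n$, so it does not give inference for $\psi$. Root-$n$ limits for $\psi$ hold after entropic regularization (Gonz\'alez-Sanz et al., 2022; Goldfeld et al., 2024), but regularization changes the estimand. For the unregularized plan, the survey of Balakrishnan et al.\ (2025) asks whether inference is possible for the colocalization curve, which is a parameter of this type. The closest result we know is by Kono (2026), who proves efficiency of empirical plug-in estimators of transport functionals. That work takes one marginal as known and restricts the dimension, and it leaves both extensions open. We are not aware of any earlier minimax analysis of $\psi$ below the root-$n$ regime.

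Our approach comes from the work of Kennedy (2020) on heterogeneous causal effects. There, an influence function reduces the bias to a product of nuisance errors. The factors are then fitted on separate samples, as in Newey and Robins (2018), so that their noise does not contribute to the bias and they can be heavily undersmoothed. We show that transport plans have the same product structure, and that pushing the idea to higher order is optimal.

Section~\ref{sec:setup} gives the setup and an illustration. Our contributions are then: (i) a product expansion for $\psi$ (Section~\ref{sec:exp}); (ii) a multi-split estimator, with rates and efficient limit theory (Section~\ref{sec:est}); and (iii) matching lower bounds (Section~\ref{sec:lower}). Each section opens with the work most relevant to it. Proofs are in Section~\ref{sec:proofs}.

\section{Setup \& Illustration}\label{sec:setup}

We observe independent samples $X_1,\dots,X_n\sim p$ and $Y_1,\dots,Y_n\sim q$ on the torus $\Td=\mathbb R^d/\mathbb Z^d$, with $d\ge2$. The model $\Theta(s,L)$ consists of the pairs $\theta=(p,q)$ of densities that have H\"older norm $\|\cdot\|_{C^s}$ at most $L$ and are bounded below by $1/L$. As usual in Schauder theory, $s>0$ is not an integer.

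Let $\Pi_\theta$ be the optimal plan for the squared geodesic distance. We use the following result of Cordero-Erausquin (1999), which builds on Caffarelli (1992); see also Manole et al.\ (2024, Section 2.2). The plan $\Pi_\theta$ is the law of $(X,T_\theta(X))$. Here $T_\theta$ is the unique map that pushes $p$ to $q$ and has the form $x+\nabla f(x)$, with $f$ periodic and $|x|^2/2+f$ convex. Moreover, $\|\nabla f\|_{C^{1+s}}\le C(d,s,L)$. Since
\[ q(T_\theta)\det DT_\theta=p, \]
the eigenvalues of the symmetric matrix $DT_\theta$ are bounded above and away from zero, uniformly over the model. For a known function $\eta$ on $\Td\times\Td$, our target is
\[ \psi(\theta)=\int\eta\,d\Pi_\theta=\int\eta\{x,T_\theta(x)\}\,p(x)\,dx . \]

\subsection{Notation}

We write $\|f\|$ for the $L_2$ norm. For $u$ with mean zero, $\|u\|_{-1}=\sup\{|\int fu|:\|\nabla f\|\le1\}=\|\nabla\Delta^{-1}u\|$. Operators act on pairs componentwise, the norm of a pair is the sum of the two norms, and $\langle(f,g),(u,v)\rangle=\int fu+\int gv$. The pair of empirical measures is $\Pb_n$. The adjugate of a matrix is $\adj$. Constants in $\lesssim$ do not depend on $n$ or $\theta$.

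Fix a smooth even function $\chi$ that equals one on $[-1/2,1/2]^d$ and is supported in $[-1,1]^d$. Let $S_j$ multiply the $k$th Fourier coefficient by $\chi(k/2^j)$. Finally, set
\[ \alpha_m=\frac1{2s+d-d/m},\qquad\text{so that}\qquad \alpha_2=\frac2{4s+d}\quad\text{and}\quad\alpha_\infty=\frac1{2s+d}. \]

\subsection{Simple Motivating Illustration}\label{sec:ill}

Take $\eta(x,y)=\sin\{2\pi(y_1-x_1)\}/2\pi$, which measures the net displacement along the first axis. Let
\[ p=1+a\sin(2\pi Kx_1),\qquad q=1+a\sin(2\pi Kx_1+\beta). \]
To first order in $a$ the map is $x+\nabla h$ with $\Delta h=p-q$, and so
\[ \psi\approx\int(p-1)\,\partial_1h=-\frac{a^2\sin\beta}{4\pi K}. \]
This suggests two things. First, $s$-smooth densities allow $a\asymp K^{-s}$, so ignoring frequency $K$ costs $K^{-1-2s}$. A standard density estimate stops at $K=n^{\alpha_\infty}$, and to do better we must undersmooth.

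Second, the contribution of frequency $K$ depends on the relative phase $\beta$ of the two densities. In general this phase is measured after transporting one density to the other, and it is reversed by a displacement of order $1/K$. The map can only be learned to precision $n^{-(1+s)\alpha_\infty}$. We should therefore expect undersmoothing to stop helping at $K=n^{(1+s)\alpha_\infty}$. The results below confirm both predictions.

\section{General Product Expansion}\label{sec:exp}

Linearizations of the Monge--Amp\`ere equation appear in Loeper (2005), Manole et al.\ (2023) and Gonz\'alez-Sanz and Sheng (2024). Kono (2026) identifies influence functions through a linear elliptic equation, and we do the same. What we need in addition is the form of the remainder when both marginals are unknown.

Given $\theta=(p,q)$, write $T=T_\theta$ and put $A_\theta=p\,(DT)^{-1}=q(T)\adj DT$ and $\cL_\theta h=\dv(A_\theta\nabla h)$. Let $\zeta_\theta$ be the mean-zero solution of
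\begin{equation}\label{eq:zeta}
\cL_\theta\zeta_\theta=\dv\{p\,\nabla_y\eta(\cdot,T)\}.
\end{equation}
Define the pair of functions $\phi_\theta=(\phi^X_\theta,\phi^Y_\theta)$ and the vector field $b_\theta$ by
\begin{equation}\label{eq:phi}
\phi^X_\theta=\eta(\cdot,T)-\zeta_\theta,\qquad \phi^Y_\theta=\zeta_\theta\circ T^{-1},\qquad b_\theta=\nabla_y\eta(\cdot,T)-(\nabla\phi_\theta^Y)(T).
\end{equation}
Then $\langle\phi_\theta,\theta\rangle=\psi(\theta)$, and \eqref{eq:zeta} says that $\dv(p\,b_\theta)=0$.

\begin{proposition}\label{prop:exp}
Let $\|\eta\|_{C^{1+s}}\le1$ and fix $\kappa$ with $s/(1+s)<\kappa<\min(s,1)$. Let $\theta,\vartheta\in\Theta(s,L)$ and $(u,v)=\theta-\vartheta$. Then $\|\phi_\vartheta\|_{C^{1+s}}\lesssim1$, $\|T_\theta-T_\vartheta\|\lesssim\|\theta-\vartheta\|_{-1}$, and
\begin{equation}\label{eq:exp}
\psi(\theta)=\langle\phi_\vartheta,\theta\rangle+\int u\;b_\vartheta\cdot(T_\theta-T_\vartheta)+O\big(\|\theta-\vartheta\|_{-1}^{1+\kappa}\big).
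\end{equation}
If $\vartheta\to\theta$ uniformly within $\Theta(s,L)$, then $T_\vartheta$, $DT_\vartheta$, $A_\vartheta$, $b_\vartheta$ and $\phi_\vartheta$ converge uniformly. This remains true if $\eta$ also varies within the unit ball of $C^{1+s}$ and converges in $C^1$.
\end{proposition}

Thus $\psi$ has derivative $\phi_\theta$, and after centering this is the efficient influence function. If $\widehat\theta$ is a pilot estimate from another sample, the first-order estimator $\langle\phi_{\widehat\theta},\Pb_n\rangle$ is the analogue of the DR-Learner. Its leading bias is a density error times a map error. At the usual rates this product has order $n^{-(1+2s)/(2s+d)}$, which is negligible only if $s>d/2-1$.

\begin{remark}\label{rem:generic}
The product term vanishes when $b_\theta\equiv0$. By \eqref{eq:zeta} and \eqref{eq:phi}, this happens exactly when $y\mapsto\nabla_y\eta(T^{-1}y,y)$ is the gradient of a periodic function. That is so for additive $\eta$, and for the transport cost itself, but it is exceptional.

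To see this, let $\theta$ be smooth and let $E=(\partial_{y_i}\partial_{x_j}\eta)_{ij}$ at a point $(x,T(x))$. The field above can be a gradient only if $E\,DT(x)^{-1}$ is symmetric. Replace $T$ by $T+\nabla g$, with $g$ small and $\nabla g(x)=0$, and replace $p$ by the density that this map sends to $q$. Then $DT(x)^{-1}$ ranges over an open set of symmetric matrices, and symmetry can persist only if $E$ is a multiple of the identity. For any other $E$, there are smooth pairs arbitrarily close to $\theta$ with $b\not\equiv0$.
\end{remark}

\section{Multi-Split Estimator}\label{sec:est}

\subsection{Previous Work}

Higher-order corrections for functionals go back to Bickel and Ritov (1988), Birg\'e and Massart (1995) and Robins et al.\ (2008). Keeping only some combinations of resolution levels in terms of order three and above is an idea of Kerkyacharian and Picard (1996) and Robins et al.\ (2008). Koltchinskii and Li (2023) evaluate Taylor polynomials at independent estimates, for functionals that are smooth on a fixed Banach space.

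Our difficulty is that the Monge--Amp\`ere equation contains the composition $q(T)$, so that differentiating $\psi$ uses up derivatives of $q$. We show that $\psi$ is nevertheless analytic on densities of frequency at most $K$, in a neighborhood where the map moves by less than a multiple of $1/K$.

\subsection{Construction \& Analysis}

Fix $0<\delta<s\alpha_\infty$ and put
\[ \alpha=\min\{\alpha_2,\ (1+s)\alpha_\infty-\delta\},\quad j_0=\lceil\alpha_\infty\log_2n\rceil,\quad J=\lfloor\alpha\log_2n\rfloor,\quad M=\lceil2/\delta\rceil . \]
We take $n$ large enough that $J>j_0$. Let $\psi^\dagger$ be the functional whose test function is $\eta^\dagger=S_{j_0}\eta$, where the smoothing is done on $\mathbb T^{2d}$. For a tuple $\mathbf j$ with $J\ge j_1\ge\dots\ge j_m\ge j_0$, write $K_l=2^{j_l}$, and let $c(\mathbf j)$ be its number of distinct orderings divided by $m!$. Let $\mathcal J_m$ contain all such tuples if $m\le2$. For $m\ge3$, let it contain those with
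\begin{equation}\label{eq:keep}
K_1^{2s}\prod_{l=2}^mK_l^{2s+d}\le n^m .
\end{equation}

\begin{algorithm}[Multi-split estimator]\label{alg}
Divide both samples into $M+1$ folds of equal size, discarding at most $M$ observations from each. Let $\Pb^0,\dots,\Pb^M$ be the pairs of empirical measures of the folds.
\begin{enumerate}
\item[Step 1.] Nuisance training:
\begin{enumerate}
\item Compute the pilot $\widehat\theta=S_{j_0}\Pb^0$. If it is not positive, let Step 2 return zero.
\item For $l=1,\dots,M$, compute the increments $\widehat w^{\,l}_{j_0}=S_{j_0}\Pb^l-\widehat\theta$ and $\widehat w^{\,l}_j=(S_j-S_{j-1})\Pb^l$ for $j_0<j\le J$.
\end{enumerate}
\item[Step 2.] Bias correction: With $B_m$ the $m$th derivative of $\psi^\dagger$ at $\widehat\theta$, compute
\begin{equation}\label{eq:est}
\widetilde\psi=\psi^\dagger(\widehat\theta)+\sum_{m=1}^M\sum_{\mathbf j\in\mathcal J_m}c(\mathbf j)\,B_m\big[\widehat w^{\,1}_{j_1},\dots,\widehat w^{\,m}_{j_m}\big],
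\end{equation}
and clip the result at $\pm2\|\eta\|_\infty$.
\item[Step 3.] Cross-fitting: Rotate the folds cyclically, and let $\widehat\psi$ be the average of the $M+1$ results.
\end{enumerate}
\end{algorithm}

\begin{remark}
Each argument of $B_m$ comes from its own fold, so the conditional mean of a term is its value at the true increments. This is the role that double sample splitting plays in the lp-R-Learner of Kennedy (2020). It allows $2^{Jd}$ to exceed $n$, in which case $S_J\Pb^l$ is not even consistent. Rule \eqref{eq:keep} keeps a term when a bound on its standard deviation is smaller than a bound on its size.
\end{remark}

\begin{theorem}\label{thm:upper}
Let $\|\eta\|_{C^r}\le1$ for an integer $r>s+d/2$. Then
\[ \sup_{\theta\in\Theta(s,L)}\big[\E\{\widehat\psi-\psi(\theta)\}^2\big]^{1/2}\lesssim n^{-1/2}+n^{-(1+2s)\alpha}. \]
If $(1+2s)\alpha>1/2$, then for every $\theta\in\Theta(s,L)$,
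\begin{equation}\label{eq:lin}
\widehat\psi-\psi(\theta)=\langle\phi_\theta,\Pb_n-\theta\rangle+o_\Pb(n^{-1/2}).
\end{equation}
\end{theorem}

The condition $(1+2s)\alpha>1/2$ holds for small $\delta$ exactly when $s$ exceeds
\[ s^*=\max\Big\{\frac d4-1,\ \frac{\sqrt{d-1}-1}2\Big\}. \]
In that case $\sqrt n(\widehat\psi-\psi)\rightsquigarrow N(0,\sigma^2)$, where $\sigma^2=\var\phi^X_\theta(X)+\var\phi^Y_\theta(Y)$. At interior points of the model, \eqref{eq:lin} implies that $\widehat\psi$ is efficient (van der Vaart, 1998, Lemma 25.23). The proof also shows that the estimated influence function is consistent in $L_2$. Its sample variance on a held-out fold therefore gives valid Wald intervals whenever $\sigma>0$. The table compares $s^*$ with the first-order condition.
\begin{center}
\begin{tabular}{l|ccccccc}
dimension $d$&2&3&4&5&8&12&20\\\hline
first-order condition $d/2-1$&0&0.5&1&1.5&3&5&9\\
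threshold $s^*$&0&0.21&0.37&0.5&1&2&4
\end{tabular}
\end{center}

\subsection{Examples \& Illustrations}

Our first application is to the whole plan. Let $(\eta_k)_{k\in\mathbb Z^{2d}}$ be the real Fourier basis of $\mathbb T^{2d}$, and let $\|\mu\|_{H^{-t}}^2=\sum_k(1+|k|)^{-2t}\mu(\eta_k)^2$. Define $\widehat\Pi$ by letting $\widehat\Pi(\eta_k)$ be the output of Algorithm~\ref{alg} for $\eta_k$.

\begin{corollary}\label{cor:plan}
For $t>r+d$, the root mean square of $\|\widehat\Pi-\Pi_\theta\|_{H^{-t}}$ obeys the bound of Theorem~\ref{thm:upper}. If $(1+2s)\alpha>1/2$, then $\sqrt n(\widehat\Pi-\Pi_\theta)$ converges weakly in $H^{-t}$ to a centered Gaussian element.
\end{corollary}

Our second application is to the colocalization curve of Tameling et al.\ (2021), the fraction of mass that is moved a distance at most $\tau$. For $0<\tau<1/2$ its test function has the form $\eta=1\{F\le0\}$, with $F$ smooth on $\mathbb T^{2d}$. Put $G_\theta=F(\cdot,T_\theta)$. We replace \eqref{eq:zeta} by the requirement that $\zeta_\theta\in L_2$ has mean zero and satisfies
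\begin{equation}\label{eq:surf}
\int\zeta_\theta\,\cL_\theta h=\Lambda_\theta(h)\equiv\int_{\{G_\theta=0\}}\frac{p\,\nabla_yF(\cdot,T_\theta)\cdot\nabla h}{|\nabla G_\theta|}\,dS\qquad\text{for all }h\in H^2 .
\end{equation}
We then define $\phi_\theta$ by \eqref{eq:phi}.

\begin{theorem}\label{thm:otc}
Let $\eta=1\{F\le0\}$ and $\theta\in\Theta(s,L)$ with $s>\max(1,d/2-1)$. Assume $\nabla G_\theta\ne0$ on $\{G_\theta=0\}$. Then $\phi_\theta$ is well defined and is the derivative of $\psi$ at $\theta$ in smooth directions. Moreover, the two-fold cross-fitted version of $\langle\phi_{\widehat\theta},\Pb^1\rangle$, set to zero when it is undefined, satisfies \eqref{eq:lin}.
\end{theorem}

This answers the question of Balakrishnan et al.\ (2025) on the torus, at each regular radius $\tau$. It uses only the first-order correction, and we do not claim that its smoothness condition is sharp.

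\section{Fundamental Limits}\label{sec:lower}

Lower bounds based on many small bumps are due to Birg\'e and Massart (1995); see also Robins et al.\ (2009). Priors with matching moments were used by Lepski et al.\ (1999) and Cai and Low (2011). We use both devices. The new ingredient is a construction on two scales, in which undetectable bumps displace the map just enough to change the relative phase of two known, much faster oscillations.

\begin{theorem}\label{thm:lower}
Let $\eta$ be smooth. Let $\theta_0\in\Theta(s,L_0)$, with $L_0<L$, be a smooth pair such that $b_{\theta_0}\not\equiv0$. Then for every $C^s$-neighborhood $\mathcal N$ of $\theta_0$ in $\Theta(s,L)$, every $\delta>0$ and all large $n$,
\[ \inf_{\widehat\psi}\sup_{\theta\in\mathcal N}\E|\widehat\psi-\psi(\theta)|\gtrsim n^{-1/2}+n^{-\frac{2(1+2s)}{4s+d}}+n^{-\frac{(1+s)(1+2s)}{2s+d}-\delta}. \]
\end{theorem}

By Remark~\ref{rem:generic}, the condition on $b_{\theta_0}$ is generic. Combining Theorems~\ref{thm:upper} and \ref{thm:lower}, with $\delta$ small, gives our main conclusion.

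\begin{corollary}\label{cor:minimax}
Under the conditions of Theorem~\ref{thm:lower}, the minimax root mean squared error over $\Theta(s,L)$ is $n^{-\rho+o(1)}$, where
\[ \rho=\min\left\{\frac12,\ \frac{2(1+2s)}{4s+d},\ \frac{(1+s)(1+2s)}{2s+d}\right\}. \]
It is of exact order $n^{-\rho}$ whenever the third term is larger than $\rho$. In particular, the root-$n$ rate is attained if $s>s^*$ and is unattainable if $s<s^*$.
\end{corollary}

The last two exponents both correspond to the error $K^{-1-2s}$ of Section~\ref{sec:ill}. In the second, $K=n^{\alpha_2}$ is the frequency at which noise overwhelms the quadratic term. In the third, $K=n^{(1+s)\alpha_\infty}$ is the frequency at which the two densities can no longer be aligned. The third is smaller than the second exactly when $4s^2<d(1-s)$. It plays no role for $s>1$, but it determines $s^*$ for $3\le d\le6$.

\section{Discussion}

We have determined the minimax exponent for generic smooth integrals of the optimal transport plan on the torus, at every noninteger smoothness and in every dimension $d\ge2$. We have also given efficient estimators above the sharp root-$n$ threshold. Several questions remain:
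\begin{enumerate}
\item What is the exact order of the $n^{o(1)}$ factor in the alignment regime?
\item Do the same rates hold on Euclidean domains, as considered by Kono (2026)? Our proofs do not treat boundaries.
\item What is the sharp threshold for discontinuous test functions such as the colocalization curve?
\item Can the rates be attained without knowing $s$?
\end{enumerate}

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}
S.~Balakrishnan, T.~Manole and L.~Wasserman (2025). Statistical inference for optimal transport maps: recent advances and perspectives. arXiv:2506.19025.

P.~Bickel and Y.~Ritov (1988). Estimating integrated squared density derivatives. \emph{Sankhy\=a A} 50.

L.~Birg\'e and P.~Massart (1995). Estimation of integral functionals of a density. \emph{Ann.\ Statist.} 23.

L.~Caffarelli (1992). The regularity of mappings with a convex potential. \emph{J.\ Amer.\ Math.\ Soc.} 5.

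T.~Cai and M.~Low (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Ann.\ Statist.} 39.

D.~Cordero-Erausquin (1999). Sur le transport de mesures p\'eriodiques. \emph{C.\ R.\ Acad.\ Sci.\ Paris} 329.

N.~Deb, P.~Ghosal and B.~Sen (2021). Rates of estimation of optimal transport maps using plug-in estimators via barycentric projections. \emph{NeurIPS}.

D.~Gilbarg and N.~Trudinger (2001). \emph{Elliptic Partial Differential Equations of Second Order}. Springer.

Z.~Goldfeld, K.~Kato, G.~Rioux and R.~Sadhu (2024). Limit theorems for entropic optimal transport maps and Sinkhorn divergence. \emph{Electron.\ J.\ Stat.} 18.

A.~Gonz\'alez-Sanz, J.-M.~Loubes and J.~Niles-Weed (2022). Weak limits of entropy regularized optimal transport; potentials, plans and divergences. arXiv preprint.

A.~Gonz\'alez-Sanz and S.~Sheng (2024). Linearization of Monge--Amp\`ere equations and statistical applications. arXiv preprint.

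J.-C.~H\"utter and P.~Rigollet (2021). Minimax estimation of smooth optimal transport maps. \emph{Ann.\ Statist.} 49.

E.~Kennedy (2020). Towards optimal doubly robust estimation of heterogeneous causal effects. arXiv:2004.14497.

G.~Kerkyacharian and D.~Picard (1996). Estimating nonquadratic functionals of a density using Haar wavelets. \emph{Ann.\ Statist.} 24.

V.~Koltchinskii and M.~Li (2023). Functional estimation in high-dimensional and infinite-dimensional models. arXiv preprint.

H.~Kono (2026). Central limit theorems for optimal transport functionals. arXiv:2610.27857.

O.~Lepski, A.~Nemirovski and V.~Spokoiny (1999). On estimation of the $L_r$ norm of a regression function. \emph{Probab.\ Theory Related Fields} 113.

G.~Loeper (2005). On the regularity of the polar factorization for time dependent maps. \emph{Calc.\ Var.} 22.

T.~Manole, S.~Balakrishnan, J.~Niles-Weed and L.~Wasserman (2023). Central limit theorems for smooth optimal transport maps. arXiv:2312.12407.

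T.~Manole, S.~Balakrishnan, J.~Niles-Weed and L.~Wasserman (2024). Plugin estimation of smooth optimal transport maps. \emph{Ann.\ Statist.} 52.

W.~Newey and J.~Robins (2018). Cross-fitting and fast remainder rates for semiparametric estimation. arXiv:1801.09138.

J.~Robins, L.~Li, E.~Tchetgen and A.~van der Vaart (2008). Higher order influence functions and minimax estimation of nonlinear functionals. \emph{IMS Collections} 2.

J.~Robins, E.~Tchetgen Tchetgen, L.~Li and A.~van der Vaart (2009). Semiparametric minimax rates. \emph{Electron.\ J.\ Stat.} 3.

C.~Tameling et al.\ (2021). Colocalization for super-resolution microscopy via optimal transport. \emph{Nature Comput.\ Sci.} 1.

A.~Tsybakov (2009). \emph{Introduction to Nonparametric Estimation}. Springer.

A.~van der Vaart (1998). \emph{Asymptotic Statistics}. Cambridge University Press.
\par}

\section{Proofs}\label{sec:proofs}

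\subsection{Standard Tools}

Let $A$ be symmetric and uniformly elliptic on $\Td$, and let $0<\epsilon<1$. We use two elliptic estimates (Gilbarg and Trudinger, 2001, Theorems 6.2, 8.32 and 9.11; higher orders follow by differentiating the equation).
\begin{itemize}
\item[(E1)] If $\dv(A\nabla h)=\dv Z$, then $\|\nabla h\|\lesssim\|Z\|$. Also $\|\nabla h\|_{C^t}\lesssim\|Z\|_{C^t}$ for noninteger $t>0$, with a constant depending on $\|A\|_{C^t}$.
\item[(E2)] If $\tr(AD^2h)=f$, then $\|D^2h\|_{\mathcal B}\lesssim\|f\|_{\mathcal B}+\|\nabla h\|_{\mathcal B}$ for $\mathcal B=L_2$ or $C^\epsilon$, with a constant depending on $\|A\|_{C^\epsilon}$.
\end{itemize}

A trigonometric polynomial $f$ of degree at most $K$ in each variable satisfies Bernstein's inequality $\|\partial_if\|_{\mathcal B}\le2\pi K\|f\|_{\mathcal B}$ for $\mathcal B=L_2,L_\infty,C^\epsilon$. Hence $\|f\|_{C^\epsilon}\lesssim K^\epsilon\|f\|_\infty$, and $\|f\|_\infty$ is comparable to a maximum over $O(K^d)$ grid points. For $f\in C^t$ we have $\|S_jf\|_{C^t}\lesssim\|f\|_{C^t}$ and
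\begin{equation}\label{eq:jack}
\|(I-S_j)f\|_\infty+2^j\|\nabla\Delta^{-1}(I-S_j)f\|_\infty\lesssim2^{-jt}\|f\|_{C^t}.
\end{equation}
The same bound holds in $C^\epsilon$, for $\epsilon<t$, with an extra factor $2^{j\epsilon}$.

Finally, let $T_t=T+t\nabla h$. The chain rule and Piola's identity $\dv\adj DT=0$ give
\begin{equation}\label{eq:piola}
(\dv Z)(T)\det DT=\dv\{\adj(DT)Z(T)\},\qquad \partial_t\{q(T_t)\det DT_t\}=\dv\{q(T_t)\adj(DT_t)\nabla h\}.
\end{equation}
By approximation these hold weakly for $C^1$ maps and continuous $q$. They also hold for complex-valued maps when $Z$ and $q$ are trigonometric polynomials.

\subsection{Proof of Proposition~\ref{prop:exp}}

The coefficient $A_\vartheta$ and the vector field in \eqref{eq:zeta} are bounded in $C^s$. By (E1), $\zeta_\vartheta$ is bounded in $C^{1+s}$, and hence so is $\phi_\vartheta$.

Write $\theta=(p,q)$, $T_\theta-T_\vartheta=\nabla h$ and $T_t=T_\vartheta+t\nabla h$. Integrating the second identity in \eqref{eq:piola} over $t$ gives the exact equation
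\begin{equation}\label{eq:exact}
\dv(\bar A\nabla h)=u-\widetilde v,\qquad \bar A=\int_0^1q(T_t)\adj(DT_t)\,dt,\qquad\widetilde v=v(T_\vartheta)\det DT_\vartheta .
\end{equation}
The matrix $\bar A$ is uniformly elliptic, and $\|\widetilde v\|_{-1}\asymp\|v\|_{-1}$ by a change of variables. So (E1) gives $\|\nabla h\|\lesssim\|\theta-\vartheta\|_{-1}$.

Put $\bar\eta(x,y)=\eta(x,y)-\phi^X_\vartheta(x)-\phi^Y_\vartheta(y)$. At $y=T_\vartheta(x)$ this function vanishes and its $y$-gradient is $b_\vartheta(x)$. Therefore
\[ \psi(\theta)-\langle\phi_\vartheta,\theta\rangle=\int p\,\bar\eta(\cdot,T_\theta)=\int p\,b_\vartheta\cdot\nabla h+O\Big(\int|\nabla h|^{1+\kappa}\Big). \]
Since $(p-u)b_\vartheta$ is divergence free, we may replace $p$ by $u$ in the first integral on the right. Jensen's inequality then gives \eqref{eq:exp}.

If $\vartheta\to\theta$ uniformly, then $T_\vartheta$ converges in $L_2$ and is bounded in $C^{1+s}$, so it converges in $C^1$. Thus $A_\vartheta$ and the vector field in \eqref{eq:zeta} converge uniformly. By (E1), $\nabla\zeta_\vartheta$ converges in $L_2$. It is bounded in $C^s$, so it converges uniformly, and the remaining claims follow. \qed

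\subsection{Proof of Theorem~\ref{thm:upper}}

Throughout, $\epsilon\in(0,\delta/2]$ is a small constant, fixed in the last step. In particular $\epsilon<\min(s,1)$.

\subsubsection{Derivative Bounds}

Let $\cV_K$ be the space of pairs of mean-zero trigonometric polynomials of degree at most $K$. For mean-zero functions, and for pairs of them, define
\[ |w|_K=\|w\|_{C^\epsilon}+K\|\nabla\Delta^{-1}w\|_{C^\epsilon}. \]

\begin{lemma}\label{lem:an}
Let $\vartheta=(p_0,q_0)\in\Theta(\epsilon,L')$ and $\eta$ be trigonometric polynomials of degree at most $K$, with $\|\eta\|_{C^2}\le1$. There is $c=c(d,\epsilon,L')>0$ such that $w\mapsto\psi(\vartheta+w)$ extends to a bounded holomorphic function on the complex ball $\{w\in\cV_K:|w|_K<c\}$. For $w_1,\dots,w_m\in\cV_K$ and any $i\le m$, its derivatives at zero satisfy
\begin{align}
|B_m[w_1,\dots,w_m]|&\lesssim\|w_i\|_{-1}\prod_{l\ne i}|w_l|_K,\label{eq:Bm}\\
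|B_2[w_1,w_2]|&\lesssim K\|w_1\|_{-1}\|w_2\|_{-1}.\label{eq:B2}
\end{align}
None of the constants depends on $K$.
\end{lemma}

\begin{proof}
Write $T_0,A_0,\cL_0,\zeta_0$ for the objects at $\vartheta$. They are smooth, but we only use bounds that are uniform over $\Theta(\epsilon,L')$. Let $\mathcal X$ be the mean-zero complex $C^\epsilon$ functions with norm $|\cdot|_K$. Let $\mathcal Y$ be the mean-zero complex $C^{2+\epsilon}$ functions with norm $\|D^2h\|_{C^\epsilon}+K\|\nabla h\|_{C^\epsilon}$.

\emph{Composition.} Let $f$ have degree at most $K$ and let $\|h\|_{\mathcal Y}\le1$. Expand
\[ f(T_0+\nabla h)=\sum_\beta(\partial^\beta f)(T_0)(\nabla h)^\beta/\beta! . \]
The map $T_0$ is bi-Lipschitz and $\|(\nabla h)^\beta\|_{C^\epsilon}\le K^{-|\beta|}$. So Bernstein's inequality gives
\begin{equation}\label{eq:comp}
\|f(T_0+\nabla h)\|_{\mathcal B}\lesssim\|f\|_{\mathcal B},\qquad\mathcal B=L_2,\ L_\infty,\ C^\epsilon .
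\end{equation}
The same argument bounds $\eta$ and $\nabla\eta$, evaluated at $(x,T_0+\nabla h)$, in supremum norm.

\emph{Solving the equation.} For $w=(u,v)\in\cV_K$ define
\[ \mathcal M(h,v)=(q_0+v)(T_0+\nabla h)\det(DT_0+D^2h)-p_0 . \]
Suppose $\|h\|_{\mathcal Y}\le1$ and $|v|_K\le1$. Then $\|\mathcal M\|_{C^\epsilon}\lesssim1$ by \eqref{eq:comp}. By \eqref{eq:piola}, with $T_t=T_0+t\nabla h$,
\[ \mathcal M(h,v)=\dv\Big\{\adj(DT_0)(\nabla\Delta^{-1}v)(T_0)+\int_0^1(q_0+v)(T_t)\adj(DT_t)\nabla h\,dt\Big\}. \]
The field in braces has $C^\epsilon$ norm $O(1/K)$. By (E1) for the Laplacian, $|\mathcal M|_K\lesssim1$. Thus $\mathcal M$, which is given by a convergent power series, is a bounded holomorphic map from the unit ball into $\mathcal X$. It vanishes at the origin, and $\partial_h\mathcal M(0,0)=\cL_0$.

The inverse $\cL_0^{-1}:\mathcal X\to\mathcal Y$ is bounded uniformly in $K$. Indeed, if $\cL_0h=f$, then (E1) gives $K\|\nabla h\|_{C^\epsilon}\lesssim|f|_K$. We can also write the equation as
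\begin{equation}\label{eq:nondiv}
\tr(A_0D^2h)=f-\det(DT_0)\,\nabla q_0(T_0)\cdot\nabla h .
\end{equation}
Since $\|\nabla q_0\|_{C^\epsilon}\lesssim K$, (E2) gives $\|D^2h\|_{C^\epsilon}\lesssim|f|_K$.

Cauchy's estimates give $\|\partial_h\mathcal M(h,v)-\cL_0\|\lesssim\|h\|_{\mathcal Y}+|v|_K$ near the origin. Hence for $|w|_K<c$, the map $h\mapsto h-\cL_0^{-1}\{\mathcal M(h,v)-u\}$ is a contraction of a small ball in $\mathcal Y$. Its fixed point $h(w)$ is holomorphic in $w$, and $\|h(w)\|_{\mathcal Y}\lesssim|w|_K$.

For real $w$ the fixed point is real. Then $T=T_0+\nabla h$ has a positive definite Jacobian and pushes $p_0+u$ to $q_0+v$, so it is the optimal map. The required extension is therefore $\int\eta(\cdot,T)(p_0+u)$.

\emph{Proof of \eqref{eq:Bm}.} Let $h'$ be the derivative of $h$ at a complex point $w$ in a direction $w'=(u',v')\in\cV_K$. By \eqref{eq:piola},
\[ \dv(A\nabla h')=\dv\{\nabla\Delta^{-1}u'-\adj(DT)(\nabla\Delta^{-1}v')(T)\},\qquad A=(q_0+v)(T)\adj DT . \]
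The expansion behind \eqref{eq:comp} gives $\|A-A_0\|_\infty\lesssim c$, so $A$ is coercive for small $c$. Testing against the complex conjugate of $h'$ and using \eqref{eq:comp} in $L_2$ gives $\|\nabla h'\|\lesssim\|w'\|_{-1}$. The function $\eta(\cdot,T)$ has bounded gradient, and therefore
\[ |D\psi(\vartheta+w)[w']|=\Big|\int\eta(\cdot,T)u'+\int(p_0+u)\nabla_y\eta(\cdot,T)\cdot\nabla h'\Big|\lesssim\|w'\|_{-1}. \]
Cauchy's estimates in $w$, together with the symmetry of $B_m$, give \eqref{eq:Bm}.

\emph{Proof of \eqref{eq:B2}.} For real $w$, write $h(tw)=th_1+t^2h_2+\cdots$, and write $\bar A=A_0+tA_1+\cdots$ in \eqref{eq:exact}. Then
\[ \cL_0h_1=u-\widetilde v,\qquad\cL_0h_2=-\dv(A_1\nabla h_1),\qquad|A_1|\lesssim|v(T_0)|+K|\nabla h_1|+|D^2h_1| . \]
We have $\|w\|\lesssim K\|w\|_{-1}$ and $\|\nabla h_1\|\lesssim\|w\|_{-1}$. So \eqref{eq:nondiv} and (E2) in $L_2$ give $\|A_1\|\lesssim K\|w\|_{-1}$. Next,
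\[ \tfrac12B_2[w,w]=\int u\,\nabla_y\eta\cdot\nabla h_1+\tfrac12\int p_0\,\nabla h_1\cdot(D_y^2\eta)\nabla h_1+\int p_0\,\nabla_y\eta\cdot\nabla h_2 . \]
By \eqref{eq:zeta}, the last integral equals $\int A_0\nabla\zeta_0\cdot\nabla h_2=-\int\nabla\zeta_0\cdot A_1\nabla h_1$, and $\nabla\zeta_0$ is bounded. Each of the three terms is thus $O(K\|w\|_{-1}^2)$. Polarization gives \eqref{eq:B2}.
\end{proof}

\subsubsection{Sizes of the Increments}

Put $a_j=2^{-js}$ and $e_j=(2^{jd}/n)^{1/2}$, so that $a_j\le a_{j_0}\asymp e_{j_0}\le e_j$ for $j\ge j_0$. Let $P_{j_0}=S_{j_0}$, and $P_j=S_j-S_{j-1}$ for $j>j_0$. Let $w_j=\E(\widehat w^{\,l}_j\mid\Pb^0)$. Then
\[ \widehat w^{\,l}_j=w_j+P_j(\Pb^l-\theta),\qquad\widehat\theta+\sum_{j=j_0}^Jw_j=S_J\theta . \]
Let $\gamma_j=n^{-1/2}P_j\mathbb W$, where $\mathbb W$ is a pair of independent Gaussian white noises with the zero frequency removed.

\begin{lemma}\label{lem:blocks}
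For $j_0\le j\le J$ we have $\E|\gamma_j|_{2^j}^2\lesssim(n^\epsilon e_j)^2$. On an event $\mathcal E$ that depends only on $\Pb^0$ and has probability $1-O(1/n)$, we have $|w_j|_{2^j}\lesssim n^\epsilon a_j$ for all such $j$.
\end{lemma}

\begin{proof}
We have $\sum_{0<|k|\le K}|k|^{-2}\lesssim K^{d-2}\log K$. So the pointwise variances of $\gamma_j$ and of $2^j\nabla\Delta^{-1}\gamma_j$ are $O(e_j^2\log n)$. Taking a maximum over a grid costs a factor $\sqrt{\log n}$, and passing to $C^\epsilon$ costs $2^{j\epsilon}$. The first claim follows, because $\alpha<1$ implies $2^{j\epsilon}\log n\lesssim n^\epsilon$.

For $j>j_0$ the second claim follows from \eqref{eq:jack}. The functions $w_{j_0}=-S_{j_0}(\Pb^0-\theta)$ and $2^{j_0}\nabla\Delta^{-1}w_{j_0}$ obey the same variance bound as above, and they are averages of terms of size $O(2^{j_0d})$. Since $e_{j_0}$ is polynomially small, Bernstein's inequality for sums and a union bound over the grid show that they are uniformly $O(e_{j_0}\log n)$ with probability $1-O(1/n)$.
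\end{proof}

From now on we condition on $\Pb^0$ and work on $\mathcal E$. Then $\|\widehat\theta-\theta\|_{C^\epsilon}\to0$, so Lemma~\ref{lem:an} applies at $\widehat\theta$, with test function a constant multiple of $\eta^\dagger$, for every $K\ge2^{j_0}$. We also have $|w|_K\le2^{-j}K|w|_{2^j}$ for $K\ge2^j$. The choice of $\alpha$ therefore gives
\begin{equation}\label{eq:small}
|w_j|_{2^J}\lesssim n^\epsilon2^{J-j(1+s)}\le n^{-\delta/2}2^{-(j-j_0)},\qquad\E|\gamma_{j_0}|_{2^J}^2\lesssim n^{-\delta}.
\end{equation}

\subsubsection{Approximation Error}

First, $|\psi^\dagger(\theta)-\psi(\theta)|\lesssim2^{-j_0r}\le n^{-r/(2s+d)}$, and this exponent exceeds $1/2$.

Next, for large $n$ both $\theta$ and $S_J\theta$ lie in $\Theta(s,L')$ for a fixed $L'$. Apply \eqref{eq:exp} to $\psi^\dagger(S_J\theta)$ with base point $\theta$, and write $\phi^\dagger$ for the derivative of $\psi^\dagger$. Since $S_{J-1}(S_J-I)=0$, the linear term equals $\langle(I-S_{J-1})\phi^\dagger_\theta,S_J\theta-\theta\rangle$. By \eqref{eq:jack}, both this term and the product term are $O(2^{-J(1+2s)})$. So is the remainder, because $(1+s)(1+\kappa)>1+2s$. Hence
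\[ |\psi^\dagger(S_J\theta)-\psi^\dagger(\theta)|\lesssim n^{-(1+2s)\alpha}. \]

Finally, \eqref{eq:small} gives $|S_J\theta-\widehat\theta|_{2^J}\lesssim n^{-\delta/2}$. By Lemma~\ref{lem:an} and the choice of $M$,
\begin{equation}\label{eq:taylor}
\psi^\dagger(S_J\theta)=\psi^\dagger(\widehat\theta)+\sum_{m=1}^M\sum_{\mathbf j}c(\mathbf j)B_m[w_{j_1},\dots,w_{j_m}]+O(1/n),
\end{equation}
where the inner sum is over all ordered tuples.

The folds are independent, so each term of \eqref{eq:est} is conditionally unbiased for the corresponding term of \eqref{eq:taylor}. By \eqref{eq:Bm} with $K=K_1$, a term omitted from \eqref{eq:est} is $O(n^{m\epsilon}U)$, where
\[ U=K_1^{m-2-s}\prod_{l=2}^mK_l^{-1-s}. \]

\subsubsection{Stochastic Error}

The terms with $m=1$ deviate from their mean by $\langle S_J\phi^\dagger_{\widehat\theta},\Pb^1-\theta\rangle$ in total.

For $m\ge2$, the deviation of a term from its mean is a sum of pieces $B^I$ over nonempty $I\subseteq\{1,\dots,m\}$. The piece $B^I$ has $P_{j_l}(\Pb^l-\theta)$ in the arguments $l\in I$ and $w_{j_l}$ in the others. For every pair $f$ of mean-zero functions,
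\begin{equation}\label{eq:gauss}
\E\langle f,P_j(\Pb^l-\theta)\rangle^2\lesssim n^{-1}\|P_jf\|^2=\E\langle f,\gamma_j\rangle^2 .
\end{equation}
Since $B^I$ is linear in each argument, we may replace its random arguments, one at a time, by independent copies of $\gamma_{j_l}$. This increases $\E(B^I)^2$ by at most a constant factor.

Let $i=\min I$ and condition on all other arguments. By \eqref{eq:Bm}, $B^I=\langle f,\gamma_{j_i}\rangle$ for some $f$ with $\|\nabla f\|\lesssim\Gamma$, where $\Gamma$ is the product of the norms $|\cdot|_{K_1}$ of the other arguments. Thus $\|P_{j_i}f\|\lesssim\Gamma$ always, and $\|P_{j_i}f\|\lesssim\Gamma/K_i$ if $j_i>j_0$. There are two cases.

If $j_i=j_0$ or $I=\{i\}$, every other argument is some $w_j$ or a copy of $\gamma_{j_0}$. By \eqref{eq:small}, $B^I$ then has root mean square $O(n^{-1/2-\delta/2})$.

Otherwise, Lemma~\ref{lem:blocks} bounds the root mean square by a multiple of
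\[ n^{m\epsilon}\,n^{-1/2}K_1^{m-1}\prod_{l=1}^mK_l^{-1}\prod_{l<i}a_{j_l}\prod_{l>i}e_{j_l}\lesssim n^{m\epsilon}V,\qquad V=n^{-m/2}K_1^{m-2}\prod_{l=2}^mK_l^{d/2-1}. \]
Here we used that every $a_j$ is at most a multiple of every $e_{j'}$.

When $m=2$, the second case means $I=\{1,2\}$, and we sharpen the bound by using \eqref{eq:B2} to take $\Gamma=K_1\|\gamma_{j_2}\|_{-1}$. For $d\ge3$ this gives a root mean square of order $K_2^{d/2-1}/n$. Summing over $j_2\le j_1\le J$ gives $2^{J(d/2-1)}/n$, which is at most $n^{-(1+2s)\alpha}$ because $\alpha\le\alpha_2$. For $d=2$ the sum is $O(n^{-1}\log^3n)$.

\subsubsection{Combining Bounds}

Rule \eqref{eq:keep} says exactly that $V\le U$. So whether it is kept or not, a tuple with $m\ge3$ contributes an error of order $n^{m\epsilon}\min(U,V)+n^{-1/2-\delta/2}$. We claim that
\begin{equation}\label{eq:claim}
\min(U,V)\le n^{-(1+ms)\alpha_m}+n^{-(1+2s)\alpha-\delta}.
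\end{equation}
If every $K_l$ equals $n^{\alpha_m}$, then $U=V=n^{-(1+ms)\alpha_m}$. Since $V$ is nondecreasing in each $K_l$, this proves \eqref{eq:claim} when $K_1\le n^{\alpha_m}$.

Now suppose $n^{\alpha_m}<K_1\le n^\alpha$, and put $\lambda=(1+s)/(s+d/2)\in(0,1]$. The upper bound $U^{1-\lambda}V^\lambda$ does not depend on $K_2,\dots,K_m$ and is monotone in $K_1$. So it suffices to check the two endpoints, and we have just checked the lower one. At $K_1=n^\alpha$, we evaluate the bound with $K_2=n^\alpha$ and $K_3=\dots=K_m=n^{\alpha_\infty}$. Then
\[ V/U=n^{\alpha/\alpha_2-1}\le1,\qquad U=n^{-(1+2s)\alpha}\,n^{(m-2)\{\alpha-(1+s)\alpha_\infty\}}\le n^{-(1+2s)\alpha-\delta}. \]
This proves \eqref{eq:claim}.

Next we show that $(1+ms)\alpha_m>(1+2s)\alpha$ for $m\ge3$. Put $\bar s=\min(s,1)$. Since $\alpha_2\le2\alpha_\infty$, we have $\alpha\le(1+\bar s)\alpha_\infty$. Therefore
\[ \frac\alpha{\alpha_m}=\Big(1-\frac2m\Big)\frac\alpha{\alpha_\infty}+\frac2m\,\frac\alpha{\alpha_2}\le1+\bar s\,\frac{m-2}m . \]
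Because $s\ne1$, we have $(1+2s)\bar s<3s\le ms$. Hence $(1+2s)\alpha/\alpha_m<1+ms$, as required.

There are $O(\log^Mn)$ tuples. For small enough $\epsilon$, the bounds above therefore combine to give, for some $c>0$,
\[ \widetilde\psi-\psi(\theta)=\langle S_J\phi^\dagger_{\widehat\theta},\Pb^1-\theta\rangle+R,\qquad\{\E(R^2\mid\Pb^0)\}^{1/2}\lesssim n^{-(1+2s)\alpha}+n^{-1/2-c}\quad\text{on }\mathcal E . \]
The linear term has variance $O(1/n)$. Clipping cannot increase the error, and it limits the contribution of $\mathcal E^c$ to the mean squared error to $O(1/n)$. Averaging over the rotations proves the risk bound.

For \eqref{eq:lin}, apply the continuity statement of Proposition~\ref{prop:exp} in $\Theta(\epsilon,L')$. It gives $\|S_J\phi^\dagger_{\widehat\theta}-\phi_\theta\|\to0$ on $\mathcal E$. So the linear term equals $\langle\phi_\theta,\Pb^1-\theta\rangle+o_\Pb(n^{-1/2})$, by Chebyshev's inequality. Clipping is inactive with probability tending to one, and each fold plays the role of $\Pb^1$ in exactly one rotation. This gives \eqref{eq:lin}. \qed

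\subsection{Proof of Corollary~\ref{cor:plan}}

The estimator is homogeneous in $\eta$, and $\|\eta_k\|_{C^r}\lesssim(1+|k|)^r$. The risk bound follows by summing Theorem~\ref{thm:upper} over $k$, since $\sum_k(1+|k|)^{2r-2t}<\infty$. In the root-$n$ regime, the same sum shows that the contribution of $|k|>k_0$ to $n\,\E\|\widehat\Pi-\Pi_\theta\|_{H^{-t}}^2$ tends to zero as $k_0\to\infty$, uniformly in $n$. Any finite set of coordinates has a joint Gaussian limit by \eqref{eq:lin}. These two facts imply weak convergence. \qed

\subsection{Proof of Theorem~\ref{thm:otc}}

Take $\epsilon<(s-1)\alpha_\infty$ small and work on the event $\mathcal E$ of Lemma~\ref{lem:blocks}. Put $w=(u,v)=\theta-\widehat\theta$. Then $|w|_{2^{j_0}}\lesssim n^\epsilon a_{j_0}$, and $\widehat\theta\to\theta$ in $C^{1+\epsilon}$. By regularity and interpolation, $T_{\widehat\theta}\to T_\theta$ and $G_{\widehat\theta}\to G_\theta$ in $C^2$. In particular, for large $n$, $|\nabla G_{\widehat\theta}|$ is bounded below in a fixed neighborhood of the zero set.

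\emph{The influence function.} Let $Z=p\,\varrho(G)\nabla G/|\nabla G|^2$, where $\varrho$ is a smooth cutoff equal to one near zero. The divergence theorem gives
\[ \Lambda(h)=\int_{\{G\le0\}}\dv\{(\nabla_yF\cdot\nabla h)Z\}. \]
This is the integral of $D^2h$ and $\nabla h$ against bounded coefficients, and these coefficients converge in $L_2$ as $\widehat\theta\to\theta$. So $\Lambda_{\widehat\theta}\to\Lambda_\theta$ in the dual of $H^2$.

Since $A_{\widehat\theta}\to A_\theta$ in $C^1$, (E1) and (E2) show that $\cL^{-1}_{\widehat\theta}\to\cL_\theta^{-1}$ as bounded operators from mean-zero $L_2$ to $H^2$. Equation \eqref{eq:surf} says that $\zeta$ represents the functional $\Lambda\circ\cL^{-1}$. So $\zeta$ exists, and $\zeta_{\widehat\theta}\to\zeta_\theta$ in $L_2$. Composition with $T_{\widehat\theta}^{-1}$ is uniformly bounded and strongly convergent on $L_2$, and $\{G_\theta=0\}$ is a null set. Hence $\|\phi_{\widehat\theta}-\phi_\theta\|\to0$.

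\emph{The bias.} Let $\nabla h=T_\theta-T_{\widehat\theta}$. The matrix $\bar A$ in \eqref{eq:exact} is bounded in $C^{1+\epsilon}$. So (E1) and \eqref{eq:piola} give
\[ \|\nabla h\|_{C^\epsilon}\lesssim\|\nabla\Delta^{-1}w\|_{C^\epsilon},\qquad\|\nabla h\|_{C^{1+\epsilon}}\lesssim\|w\|_{C^\epsilon},\qquad\|\bar A-A_{\widehat\theta}\|_{C^\epsilon}\lesssim\|w\|_{C^\epsilon}. \]
Let $h_1=\cL_{\widehat\theta}^{-1}(u-\widetilde v)$. Then $\cL_{\widehat\theta}(h-h_1)=-\dv\{(\bar A-A_{\widehat\theta})\nabla h\}$, and so
\[ \|\nabla(h-h_1)\|_\infty\lesssim R\equiv\|w\|_{C^\epsilon}\|\nabla\Delta^{-1}w\|_{C^\epsilon}\lesssim n^{2\epsilon-(1+2s)\alpha_\infty}. \]
Since $s>d/2-1$, we have $R=o(n^{-1/2})$ for small $\epsilon$.

Put $E=G_\theta-G_{\widehat\theta}=\nabla_yF\cdot\nabla h+O(|\nabla h|^2)$. The flow of $\nabla G_{\widehat\theta}/|\nabla G_{\widehat\theta}|^2$ gives coordinates $(z,t)$ near $\{G_{\widehat\theta}=0\}$ in which $G_{\widehat\theta}=t$. The volume element is Lipschitz in $t$ and equals $dS\,dt/|\nabla G_{\widehat\theta}|$ at $t=0$. In these coordinates, the boundary of $\{G_\theta\le0\}$ lies at
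\[ t=-E(z,0)+O(\|E\|_\infty\|E\|_{C^1})=-E(z,0)+O(R). \]
Integrate $p$ between the two boundaries, and replace $p$ by $p-u$ at a cost $O(R)$. This gives
\[ \psi(\theta)-\int\eta(\cdot,T_{\widehat\theta})\,p=-\Lambda_{\widehat\theta}(h_1)+O(R)=-\int\zeta_{\widehat\theta}\,(u-\widetilde v)+O(R). \]
By \eqref{eq:phi} and a change of variables, this says that $\psi(\theta)=\langle\phi_{\widehat\theta},\theta\rangle+O(R)$. Together with $\|\phi_{\widehat\theta}-\phi_\theta\|\to0$, it implies \eqref{eq:lin} as before. The same expansion, taken around $\theta$ with a small smooth perturbation $w$, shows that $\phi_\theta$ is the derivative of $\psi$. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

Write $\theta_0=(p_0,q_0)$, and write $T_0,A_0,\cL_0,b_0$ for the objects at $\theta_0$, all of which are smooth. We may assume that $\mathcal N$ is convex. Divide $\Td$ into $N^d$ cubes $Q_z=z+[0,1/N)^d$, and put $a=cN^{-s}$ for a small constant $c\le1$. Fix a nonzero smooth function $\omega$ with compact support in $(0,1)^d$, and let
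\[ g_z(x)=aN^{-2}\omega\{N(x-z)\},\qquad g=\sum_zt_zg_z,\qquad t_z\in[-1,1]. \]
Every perturbation below has $C^s$ norm $O(c)$, so it stays in $\mathcal N$ when $c$ is small.

We use the method of two fuzzy hypotheses (Tsybakov, 2009, Theorem 2.15) in the following form. Suppose two priors give marginal laws of the data within total variation distance $1/2$. Suppose also that their means of $\psi$ differ by $D$, and that their variances of $\psi$ are $o(D^2)$. Then the minimax risk is at least a multiple of $D$.

\subsubsection{Two Lemmas}

\begin{lemma}\label{lem:test}
Let $w_z=(u_z,v_z)$ have mean-zero components of size $O(a)$, supported in $Q_z$ and $T_0(Q_z)$ respectively. Suppose $\theta_t=\theta_*+\sum_zt_zw_z\in\Theta(s,L)$ for all $t$. Draw the $t_z$ independently from a law $\nu$ on $[-1,1]$, and let $\mathbb M_\nu$ be the marginal law of the data. Then
\[ \var\psi(\theta_t)\lesssim N^{-2-2s-d}. \]
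If $N=\lceil n^{\alpha_m}\rceil$, and $\nu_0,\nu_1$ have mean zero and equal moments up to order $m-1$, then for large $n$ the squared Hellinger distance between $\mathbb M_{\nu_0}$ and $\mathbb M_{\nu_1}$ is at most $C_mc^{2m}$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:exp}, $\partial\psi(\theta_t)/\partial t_z=\langle\phi_{\theta_t},w_z\rangle$. This is $O(aN^{-1-d})$, since $\phi_{\theta_t}$ is uniformly Lipschitz and $w_z$ has mean zero. The Efron--Stein inequality gives the variance bound.

Record which set $Q_z$ contains each $X_i$, and which set $T_0(Q_z)$ contains each $Y_i$. The law of these labels does not depend on $t$. Given the labels, $\mathbb M_\nu$ is a product over $z$. For a cell containing $k$ observations, the likelihood ratio with respect to $\theta_*=(p_*,q_*)$ is
\[ \ell_\nu=\int\prod_{l\le k}(1+tf_l)\,d\nu(t), \]
where $f_l$ is $u_z/p_*$ or $v_z/q_*$ evaluated at the $l$th observation. Under $\theta_*$ the $f_l$ are independent and centered, and they are bounded by some $a_1\asymp a$ with $a_1\le1/2$.

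Jensen's inequality and the bound $\log(1+x)\ge x-x^2$ give $\ell_{\nu_0}\ge e^{-ka_1^2}$. Expand the products. The terms of degree less than $m$ cancel in $\ell_{\nu_1}-\ell_{\nu_0}$, and the others are orthogonal. So the squared Hellinger distance in this cell is at most
\[ 4e^{ka_1^2}\sum_{i\ge m}\binom kia_1^{2i}. \]

The count $k$ is stochastically dominated by a binomial variable with mean $\mu\asymp nN^{-d}$. For a binomial variable and $y\ge1$, we have $\E\{\binom kiy^k\}\le(\mu y)^ie^{\mu(y-1)}/i!$. Take $y=e^{a_1^2}$, and note that $\mu a_1^2\lesssim1$ because $\alpha_m>\alpha_\infty$. The expected bound per cell is then $O\{(na^2N^{-d})^m\}$. Summing over cells gives a multiple of $N^d(na^2N^{-d})^m\le c^{2m}$.
\end{proof}

\begin{lemma}\label{lem:quad}
Let $K\to\infty$, and let $\vartheta,\vartheta+w\in\Theta(s,L)$ with $\vartheta\to\theta_0$ uniformly. Suppose $w=(u,v)$ satisfies $\|w\|_\infty\lesssim K^{-s}$ and $\|w\|_{-1}\lesssim K^{-1-s}$. Then, with $\widetilde v=v(T_\vartheta)\det DT_\vartheta$,
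\begin{align*}
&\|T_{\vartheta+w}-T_\vartheta-\nabla\cL_0^{-1}(u-\widetilde v)\|=o(K^{-1-s}),\\
&\psi(\vartheta+w)=\psi(\vartheta)+\langle\phi_\vartheta,w\rangle+\int u\,b_0\cdot\nabla\cL_0^{-1}(u-\widetilde v)+o(K^{-1-2s}).
\end{align*}
\end{lemma}

\begin{proof}
By the continuity statement of Proposition~\ref{prop:exp}, we have $\bar A\to A_0$ in \eqref{eq:exact} and $b_\vartheta\to b_0$, both uniformly. The first claim follows by applying (E1) to $\cL_0h=u-\widetilde v-\dv\{(\bar A-A_0)\nabla h\}$. Substituting it into \eqref{eq:exp} gives the second claim, since $(1+s)(1+\kappa)>1+2s$.
\end{proof}

The lemma holds along arbitrary sequences, so in the applications below its error terms are uniform in $t$.

\subsubsection{The First Two Rates}

Let $u_z=N\,b_0(z)\cdot\nabla g_z$, and define $v_z$ by $v_z(T_0)\det DT_0=\cL_0g_z$. Let $(u,v)=\sum_zt_z(u_z,v_z)$, with independent random signs $t_z$. We compare the priors $\theta_0+(u,v)$ and $\theta_0+(u,-v)$.

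Both $u$ and $\widetilde v=\cL_0g$ are divergences of fields of size $O(a/N)$. So Lemma~\ref{lem:quad} applies with $K=N$ and $\vartheta=\theta_0$. The linear terms have prior mean zero. The prior means of $\psi$ therefore differ by
\[ 2\sum_z\int u_z\,b_0\cdot\nabla g_z+o(N^{-1-2s})=\frac{2a^2}N\Big[\iint\{b_0(x)\cdot\nabla\omega(y)\}^2dx\,dy+o(1)\Big]\asymp N^{-1-2s}. \]
The double integral is positive, because $b_0\not\equiv0$ and $\omega$ has compact support.

In particular, $\psi$ is not constant on $\mathcal N$. Take a fixed segment in $\mathcal N$ whose endpoints have different values of $\psi$, and cut it into $\lceil\sqrt n\rceil$ equal pieces. Across one of the pieces, $\psi$ changes by at least a multiple of $n^{-1/2}$, while the Kullback--Leibler divergence between the laws of the data is bounded. Le Cam's two-point method gives the lower bound $n^{-1/2}$.

Now assume $(1+2s)\alpha_2<1/2$, since otherwise the second rate is dominated by the first. Take $N=\lceil n^{\alpha_2}\rceil$. Apply Lemma~\ref{lem:test} with $m=2$, and with $\nu_0$ the point mass at zero. It shows that for small $c$, both marginal laws are close to the law of the data under $\theta_0$. Our assumption implies $s<d/2$, so the prior variances are $o(N^{-2-4s})$. This gives the lower bound $n^{-(1+2s)\alpha_2}$.

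\subsubsection{The Alignment Rate}

Assume $(1+s)(1+2s)\alpha_\infty<1/2$, that is, $d>2+4s+4s^2$. Otherwise the third rate is dominated by the first. Fix an even integer $m$, and put
\[ N=\lceil n^{\alpha_m}\rceil,\qquad K=\lceil N/a\rceil\asymp N^{1+s},\qquad a'=cK^{-s}. \]

\emph{The slow perturbation.} Let $\vartheta_t=(p_0+\cL_0g,\ q_0)$. Lemma~\ref{lem:quad}, applied at frequency $N$, gives
\begin{equation}\label{eq:shift}
K\,\|T_{\vartheta_t}-T_0-\nabla g\|\to0 .
\end{equation}

\emph{The fast perturbation.} Let $\Phi$ be $2\pi$ times the first coordinate of $T_0$, and let $\beta=b_0\cdot\nabla\Phi$. Since $DT_0$ is invertible, we may relabel the coordinates so that $\beta\not\equiv0$. The function $e^{iK\Phi}$ is periodic and $\nabla\Phi$ never vanishes. One integration by parts therefore gives, for $k=1,2$,
\begin{equation}\label{eq:osc}
\Big|\int f\,e^{ikK\Phi}\Big|\lesssim K^{-1}\big(\|f\|+\|\nabla f\|\big).
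\end{equation}
Define the nonrandom perturbations
\[ u=a'\Big\{\beta\sin(K\Phi)-\int\beta\sin(K\Phi)\Big\},\qquad v(y)=a'\cos(2\pi Ky_1). \]
By \eqref{eq:osc}, they satisfy the hypotheses of Lemma~\ref{lem:quad} at frequency $K$. Apply that lemma at $\vartheta_t$ to the four choices of signs. Everything cancels except the cross term:
\begin{equation}\label{eq:four}
\sum_{\sigma_1,\sigma_2=\pm1}\sigma_1\sigma_2\,\psi\{\vartheta_t+(\sigma_1u,\sigma_2v)\}=-4C_t+o(K^{-1-2s}),\qquad C_t=\int u\,b_0\cdot\nabla\cL_0^{-1}\widetilde v,
\end{equation}
where $\widetilde v=v(T_{\vartheta_t})\det DT_{\vartheta_t}$.

\emph{The cross term.} Let
\[ f=-\frac{a'}K\,\frac{\beta^2\cos(K\Phi)}{\nabla\Phi\cdot A_0\nabla\Phi}. \]
Both $\dv(ub_0)$ and $\cL_0f$ equal $a'K\beta^2\cos(K\Phi)$, plus $a'\sin(K\Phi)$ times a fixed smooth function, plus a term of size $O(a'/K)$. By \eqref{eq:osc}, $\|\dv(ub_0)-\cL_0f\|_{-1}\lesssim a'/K$. Since also $\|\widetilde v\|_{-1}\lesssim a'/K$, we get
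\[ C_t=-\int f\widetilde v+O(a'^2/K^2). \]
Put $W=\beta^2\det DT_0/(\nabla\Phi\cdot A_0\nabla\Phi)$. This function is nonnegative and has positive integral. By \eqref{eq:shift} and the uniform convergence of $DT_{\vartheta_t}$ to $DT_0$,
\[ C_t=\frac{a'^2}K\Big\{\int W\cos(K\Phi)\cos(K\Phi+2\pi K\partial_1g)+o(1)\Big\}=\frac{a'^2}{2K}\Big\{\int W\cos(2\pi K\partial_1g)+o(1)\Big\}. \]
In the last step, the part with phase $2K\Phi$ is $O(N/K)=o(1)$ by \eqref{eq:osc}, because $K\partial_1g$ has gradient $O(Ka)=O(N)$.

Now draw the $t_z$ independently from $\nu$. Since $Ka/N\to1$, a Riemann sum gives
\[ \E_\nu C_t=\frac{a'^2}{2K}\Big\{\int W\cdot\int H\,d\nu+o(1)\Big\},\qquad H(t)=\int_{[0,1]^d}\cos\{2\pi t\,\partial_1\omega(y)\}\,dy . \]

\emph{The priors.} Because $m$ is even, $H^{(m)}(0)=\pm(2\pi)^m\int(\partial_1\omega)^m\ne0$. Let $B$ be binomial with parameters $(m,1/2)$. Let $\nu_0$ and $\nu_1$ be the laws of $\tau(B-m/2)$ given that $B$ is even and odd, respectively. Then $\int H\,d(\nu_0-\nu_1)$ equals $2^{1-m}$ times the $m$th central difference of $H$ with step $\tau$. This is nonzero for a small fixed $\tau\le2/m$. The $m$th difference of a polynomial of lower degree vanishes, so the two laws have the same moments up to order $m-1$. Both have mean zero.

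It follows that $|\E_{\nu_0}C_t-\E_{\nu_1}C_t|\asymp K^{-1-2s}$. By \eqref{eq:four}, there is at least one choice of signs for which the two prior means of $\psi\{\vartheta_t+(\sigma_1u,\sigma_2v)\}$ differ by at least a multiple of
\[ K^{-1-2s}\asymp N^{-(1+s)(1+2s)} . \]

Apply Lemma~\ref{lem:test} with $\theta_*=\theta_0+(\sigma_1u,\sigma_2v)$ and $w_z=(\cL_0g_z,0)$. For small $c$ the two marginal laws are close. The prior standard deviations are $O(N^{-1-s-d/2})$, which is of smaller order than the difference in means because $d>4s(1+s)$. This gives the lower bound $n^{-(1+s)(1+2s)\alpha_m}$. Since $\alpha_m\to\alpha_\infty$ as $m\to\infty$, taking $m$ large completes the proof. \qed

\end{document}
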